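# No melting transition in one-dimensional Riesz jellium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study particles on a line with pair potential $-|x|^{-s}$, $-1<s<0$, in a uniform neutralizing background. This system has been conjectured to melt in two steps, from a crystal to a quasi-solid and then to a fluid. We show that it does not. The free energy is real analytic at every positive temperature, and the bulk limit exists and is the same for periodic and interval boundary conditions. Each Bragg intensity is real analytic in the temperature and is positive outside a discrete set.

## 1. Introduction

### The model

Fix $s\in(-1,0)$ and let $v(x)=-|x|^{-s}$. Put $x_0=0$ and $f(x)=\#\{j\ge1:x_j\le x\}-x$ on $[0,N]$.

- In the *interval model*, $0<x_1<\dots<x_N<N$. We extend $f$ by zero and set $H^{\rm int}=\frac12\iint v(x-y)\,df(x)\,df(y)$.
- In the *periodic model*, $0<x_1<\dots<x_N=N$. We extend $f$ periodically and set $H^{\rm per}=\frac12\sum_{i,j=1}^Nv_N(x_i-x_j)$, where $v_N$ is the zero-mean $N$-periodization of $v$.

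The partition functions $Z_N^{\rm int}$ and $Z_N^{\rm per}$ are the integrals of $e^{-\beta H}$ over these ordered configurations. The gaps are $y_j=x_j-x_{j-1}$.

### Previous results

For the Coulomb exponent $s=-1$, Kunz [K] proved that the free energy is analytic, and Aizenman and Martin [AM] proved translation symmetry breaking at all temperatures. Ducatez [Du] extended analyticity to inhomogeneous backgrounds. These proofs rely on the force being independent of distance. The general one-dimensional analyticity theorems [Do, CO] require a bounded interaction between two half-lines and do not apply here.

For $-1<s<0$, Lewin's review [Lew] and Lelotte's simulations [Lel] led to a conjectured phase diagram, restated in [DD, Figure 1]. It has a crystal at low temperature, then a quasi-solid, then a fluid. In the last two phases the pair correlation tends to $1$ at infinity.

The best rigorous result is due to Pei [P, Theorem 1.1]. In the periodic model, for all $\beta>0$ and $0\le j\le N$,
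$$\mathbb E(x_j-j)^2\le C_s/\beta,\qquad \mathbb P(|x_j-j|>t)\le2e^{-c_s\sqrt\beta\,t}.\tag{1.1}$$
Subsequential limits therefore have bounded number variance, which gives symmetry breaking in the sense of [AGL], and they have a Bragg peak for large $\beta$. Bounded displacements alone do not give a Bragg peak: a lattice with independent uniform displacements in $[0,1]$ has none. Pei leaves open the Bragg peak at other temperatures, the uniqueness of the limit, and the equivalence of the two models. To my knowledge, analyticity of the free energy was not known in any temperature range.

### Results

**Theorem 1.** *Let $-1<s<0$.*

1. *The limit $p(\beta)=\lim N^{-1}\log Z_N^{\rm int}=\lim N^{-1}\log Z_N^{\rm per}$ exists and is real analytic on $(0,\infty)$.*
2. *For each $\beta>0$ there is a stationary ergodic law $\mu_\beta$ on gap sequences such that, in both models and for every bounded continuous $\psi$ on $\mathbb R^d$,*
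$$\frac1N\sum_{i=0}^{N-d}\psi(y_{i+1},\dots,y_{i+d})\longrightarrow\mu_\beta(\psi)\quad\text{in probability.}$$
*The characteristic functions of the finite marginals of $\mu_\beta$ are real analytic in $\beta$.*
3. *For each $k\in2\pi\mathbb Z$, the Bragg intensity*
$$B_k(\beta)=\lim_{n\to\infty}\mu_\beta\Big(\Big|\frac1n\sum_{j=1}^ne^{\mathrm ikx_j}\Big|^2\Big),\qquad x_j=y_1+\dots+y_j,$$
*is real analytic on $(0,\infty)$. Its zero set is bounded and has no accumulation point in $(0,\infty)$.*

By cyclic symmetry, part 2 implies that the periodic gas seen from a particle converges to $\mu_\beta$.

**Corollary 2.** *Let $\mathfrak g=\mu_\beta(\sum_{j\ge1}\delta_{x_j})$ be the pair correlation measure. For $k\in2\pi\mathbb Z$,*
$$\lim_{R\to\infty}\frac1R\int_0^Re^{\mathrm ikr}\,\mathfrak g(dr)=B_k(\beta).$$
*For all $\beta$ outside a discrete set, the pair correlation does not tend to a constant, and $\mu_\beta$ is the gap law of a $\mathbb Z$-invariant point process with nonconstant periodic density.*

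Thus no interval of temperatures is fluid or quasi-solid, and the conjectured diagram is false. I do not know whether the discrete exceptional set is empty.

### Method

The particles to the left of a point act on those to its right exactly as an inhomogeneous background. A change of variables flattens this background. We cut the line at stopping times where the background is controlled, and obtain a Markov chain whose weights are power series in the background. A fixed-point argument normalizes this chain analytically in $\beta$.

The changes of variables follow the transport method for log and Coulomb gases [BFG, LS]. The stopping times are analogues of hyperbolic times [A]. The weighted $\ell^1$ norm of Section 6 is in the spirit of [KT]. The use of analyticity to propagate crystalline order goes back to Kunz.

**Conventions.** Fix $\beta_0>0$ and let $\beta\in[\beta_0/2,2\beta_0]$. Put $a=(1+s)/2\in(0,\frac12)$. Fix $\gamma\in(0,a)$ with $a+3\gamma<\frac12$, and set
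$$\alpha=1-a-2\gamma,\qquad\alpha'=\alpha-\gamma>\tfrac12 .$$
Constants, including those in $\lesssim$, depend only on $s$ and $\beta_0$ unless stated otherwise. In particular they do not depend on $N$ or on the large scale $L$ introduced in Section 4.

## 2. The gas on a half-line

For $f$ locally of bounded variation and vanishing on $(-\infty,0)$, define
$$Df(x)=\int_{[0,x)}(x-y)^{-a}df(y),\qquad Iu(x)=\kappa\int_{-\infty}^x(x-y)^{a-1}u(y)\,dy,\qquad\kappa=\frac{\sin\pi a}\pi .$$
Abel's formula gives $IDf(x)=f(x-)$. The operator $D$ is the Fourier multiplier $\Gamma(1-a)(\mathrm ik)^a$. It extends to an isomorphism $\dot H^a(\mathbb R)\to L^2(\mathbb R)$ with inverse $I$, and
$$\|Df\|_2^2=c_a\iint\frac{(f(x)-f(y))^2}{|x-y|^{1+2a}}\,dx\,dy.\tag{2.1}$$
Both operators are *causal*: the output on $(-\infty,x)$ depends only on the input there.

The Fourier transform of $v$ is a positive multiple of $|k|^{2a-2}$. After rescaling $\beta$ by a constant, we may therefore assume that $H^{\rm int}=\|Df\|_2^2$. Then $H^{\rm per}$ is the right side of (2.1) with $x$ restricted to one period.

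For a configuration $0<x_1<x_2<\cdots$, let $f(x)=\#\{j\ge1:x_j\le x\}-x$ for all $x\ge0$. Define
$$\Psi=Df,\qquad H(\ell)=\int_0^\ell\Psi^2,\qquad\mathsf e=(1+\Psi^2)\,dx+\sum_{j\ge1}\delta_{x_j}.$$
Let $\mathbb P_N$ be the law with density $e^{-\beta H(x_N)}/Z_N$ on $\Omega_N=\{0<x_1<\dots<x_N\}$, and set $Z_0=1$. Under $\mathbb P_N$ we set $\Psi$ and $\mathsf e$ to zero beyond $x_N$.

**Lemma 3.** *$Z_N\le C^N$ and $Z_{N+1}\ge Z_N/C$.*

*Proof.* We have $\|f\|_{L^2(0,S)}^2\lesssim S^{2a}H(S)$. If $S=x_N\ge2N$, the left side is at least $S^3/24$, so $H(x_N)\gtrsim x_N$. Integrating gives the first bound.

For the second, shift a configuration by $1$ and add a uniform particle in $(0,1)$. The field of this particle together with the background on $(0,1)$ has mean zero and bounded $L^2$ norm. The mean energy thus increases by at most $C$, and Jensen's inequality concludes. ∎

In particular $p^*(\beta)=\limsup N^{-1}\log Z_N$ is finite.

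Write $\kappa x^{a-1}=\int_0^\infty e^{-\lambda x}\nu(d\lambda)$, where $\nu$ is a constant times $\lambda^{-a}d\lambda$. The *memory* at $\xi$ is
$$M_\lambda(\xi)=\int_0^\xi e^{-\lambda(\xi-y)}\Psi(y)\,dy,\qquad\text{so that}\qquad f(\xi-)=\int M_\lambda(\xi)\,d\nu .\tag{2.2}$$
For a function $M=(M_\lambda)_{\lambda>0}$, put
$$b_M(x)=\int(e^{-\lambda x}-1)M_\lambda\,d\nu\quad(x\ge0),\qquad\Psi_M=D(f-b_M),\qquad Z_N(M)=\int_{\Omega_N}e^{-\beta\int_0^{x_N}\Psi_M^2}.$$
Splitting the integral $f-b_M=I\Psi_M$ at a point $\xi$ that is not a particle gives the following *Markov property*. The function $\Psi_M(\xi+\cdot)$ is the field $\Psi_{M'}$ of the particles to the right of $\xi$, viewed from $\xi$, where
$$M'_\lambda=e^{-\lambda\xi}M_\lambda+\int_0^\xi e^{-\lambda(\xi-y)}\Psi_M(y)\,dy.\tag{2.3}$$

## 3. Flattening the background

For $\tau\ge1$, a *$\tau$-profile* is a function $\delta>0$ on $[0,\infty)$ such that $(\tau+t)^\gamma\delta(t)$ is nonincreasing and $(\tau+t)^{1+\gamma}\delta(t)$ is nondecreasing. Sums of $\tau$-profiles are $\tau$-profiles.

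In this section $f,\Psi,H,\mathsf e$ belong to a *reference configuration* $(t_j)$, and $\mathcal W$ is a commutative unital Banach algebra. For $X:[0,\infty)\to\mathcal W$ with $X(0)=0$, set
$$\Psi^X(t)=\int_{[0,t)}(X(t)-X(u))^{-a}df(u).$$
For real $X$, this is $D(f\circ X^{-1})$ evaluated at $X(t)$.

**Lemma 4.** *Let $\delta$ be a $\tau$-profile with $\delta(0)\le\frac1{10}$. Suppose $\|X'-1\|\le\delta$ and $\|X''(t)\|\le\delta(t)/(\tau+t)$. Then*
$$\|\Psi^X(t)-\Psi(t)\|\lesssim\delta(t)|\Psi(t)|+\int_0^t\Theta(t,r)|\Psi(r)|\,dr,\tag{3.1}$$
*for a kernel $\Theta\ge0$ satisfying*
$$\Theta(t,r)\lesssim\frac{\delta(r)}{\tau+t},\qquad\int_0^t\Theta(t,r)\,dr\lesssim\delta(t),\qquad\int_r^\infty\Theta(t,r)\,dt\lesssim\delta(r).\tag{3.2}$$
*Moreover, for all $\ell$,*
$$\Big\|\int_0^\ell(\Psi^X)^2X'\,dt-H(\ell)\Big\|\lesssim\int_0^\ell\delta\,\Psi^2.\tag{3.3}$$
*If $X$ is real and $C^1$, then (3.3) requires the hypothesis on $X''$ only for $t\ge2\tau$.*

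*Proof.* Fix $t$ and put
$$B(u)=\Big(\frac{X(t)-X(u)}{t-u}\Big)^{-a},\qquad A(r)=\kappa\int_0^1B(r+\vartheta(t-r))\,\vartheta^{a-1}(1-\vartheta)^{-a}d\vartheta .$$
Fubini's theorem gives $\int_y^tA(r)(r-y)^{-a}dr=\int_y^tB(u)(t-u)^{-a}du$. Differentiate in $y$ and integrate against $df(y)$ to get
$$\Psi^X(t)=X'(t)^{-a}\Psi(t)-\int_0^tA'(r)\Psi(r)\,dr .$$
We have $\|B'(u)\|\lesssim\delta(u)/(\tau+t)$. For $t\le\tau$ or $u\ge t/2$, this follows from the bound on $X''$ on $[u,t]$. Otherwise it follows from $\|B'(u)\|\lesssim\delta(u)/(t-u)$. So (3.1) holds with
$$\Theta(t,r)=\frac1{\tau+t}\int_r^t\delta(u)(u-r)^{a-1}(t-u)^{-a}du .$$
The first bound in (3.2) is clear. The two integrals in (3.2) are bounded by constants times
$$\frac1{\tau+t}\int_0^t\delta(u)u^a(t-u)^{-a}du\qquad\text{and}\qquad\int_r^\infty\delta(u)(u-r)^{a-1}(\tau+u)^{-a}du .$$
In the first use $\delta(u)\le\delta(t)(\frac{\tau+t}{\tau+u})^{1+\gamma}$ and $\gamma<a$. In the second use $\delta(u)\le\delta(r)(\frac{\tau+r}{\tau+u})^\gamma$. This proves (3.2). Then (3.3) follows from (3.1), (3.2) and Cauchy–Schwarz.

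For the last assertion, (3.1) remains valid for $t\ge4\tau$, so it suffices to treat $\ell\le4\tau$. The function $f_1=I(\Psi1_{[0,\ell]})$ agrees with $f$ up to $\ell$, and $\|Df_1\|_2^2=H(\ell)$. Extend $X|_{[0,\ell]}$ to $\mathbb R$ with slope one. By causality and (2.1),
$$\int_0^\ell(\Psi^X)^2X'\le\|D(f_1\circ X^{-1})\|_2^2\le(1+C\delta(0))H(\ell).$$
Exchanging $f$ and $f\circ X^{-1}$ gives the reverse bound. Finally, $\delta(0)\lesssim\delta$ on $[0,4\tau]$. ∎

Now let $0<\lambda_0\le1$ and $\tilde\lambda=\lambda\wedge\lambda_0$. A $1$-profile $\delta$ *controls* a $\mathcal W$-valued function $M$ if
$$\int\tilde\lambda e^{-\tilde\lambda t/2}\|M_\lambda\|\,d\nu\le\delta(t)\qquad(t\ge0).$$
Put $\tilde b(x)=\int(e^{-\tilde\lambda x}-1)M_\lambda\,d\nu$. A direct computation shows that $R=D(\tilde b-b_M)$ equals
$$R(x)=x^{-a}\int_{\lambda>\lambda_0}\big(\Phi(\lambda_0x)-\Phi(\lambda x)\big)M_\lambda\,d\nu,\qquad\Phi(z)=1-z\int_0^1(1-\vartheta)^{-a}e^{-z\vartheta}d\vartheta .$$
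Splitting the last integral at $\frac12$ shows that $|\Phi(z)|\lesssim(1+|z|)^{-1}$ for $|\arg z|\le\pi/4$.

**Proposition 5.** *There are $\eta_0,C_0>0$, independent of $\lambda_0$, with the following property. If $\delta$ controls $M$ and $\delta(0)\le\eta_0$, then $X+\tilde b(X)=t$ has a unique solution with $\|X(t)-t\|\le t/10$, and $\|X'-1\|\le2\delta$. Define*
$$\Psi^M=\Psi^X+R(X),\qquad H_M(\ell)=\int_0^\ell(\Psi^M)^2X',\qquad\mathcal J_M(\ell)=\sum_{t_j\le\ell}\log X'(t_j).$$
*Then*
$$\|\Psi^MX'-\Psi\|(t)\lesssim\delta(t)|\Psi(t)|+\int_0^t\Theta(t,r)|\Psi(r)|\,dr+\lambda_0^{-2}t^{-a}(1+t)^{-1},\tag{3.4}$$
$$\|H_M(\ell)-H(\ell)\|+\|\mathcal J_M(\ell)\|\le C_0\Big(\int_{[0,\ell]}\delta\,d\mathsf e+\lambda_0^{-4}\Big).\tag{3.5}$$

*Proof.* If $\|x-t\|\le t/10$, then $\|e^{-\lambda x}\|\le e^{-0.9\lambda t}$. Hence
$$\|\tilde b(x)\|\le2t\delta(0),\qquad\|\tilde b'(x)\|\le\delta(t),\qquad\|\tilde b''(x)\|\lesssim\delta(t)/(1+t).$$
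The contraction principle gives $X$, with $X'=(1+\tilde b'(X))^{-1}$. Lemma 4 applies with the profile $C\delta$.

Control at $t=0$ gives $\int_{\lambda>\lambda_0}\|M_\lambda\|d\nu\le\delta(0)/\lambda_0$. Expand $x^{-a}\Phi(\lambda x)$ in the disc $|x-t|\le t/2$ and use Cauchy's estimates. This gives
$$\|R(X(t))\|\lesssim\delta(0)\lambda_0^{-2}t^{-a}(1+t)^{-1},$$
and hence (3.4). Since $\delta(t)\ge\delta(0)(1+t)^{-1-\gamma}$, we also get $\int\|R(X)\|^2/\delta\lesssim\lambda_0^{-4}$. Now (3.5) follows from Lemma 4 and $2\|\Psi^XR(X)\|\le\delta\|\Psi^X\|^2+\|R(X)\|^2/\delta$. ∎

For real $M$, the value $\Psi^M(t)$ is the field $\Psi_M$ of the configuration $(X(t_j))$ at the point $X(t)$. The substitution $x_j=X(t_j)$ therefore gives
$$Z_N(M)=Z_N\,\mathbb E_Ne^{U_M},\qquad U_M=-\beta(H_M-H)+\mathcal J_M,\tag{3.6}$$
where $U_M$ is evaluated at the last particle.

## 4. Estimates at real temperature

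Call $x$ *$K$-regular* for a measure $\mathsf m$ if $\mathsf m[x-r,x)\le Kr$ for all $0<r\le x$. This condition is closed under decreasing limits of $x$. By the Hardy–Littlewood inequality, the other points of $[0,t]$ have Lebesgue measure at most $2\mathsf m[0,t]/K$. At a regular point, every nonincreasing $\phi\ge0$ satisfies
$$\int_{[0,x)}\phi(x-y)\,\mathsf m(dy)\le K\int_0^x\phi .\tag{4.1}$$

**Proposition 6.** *There are $K_0,c_0>0$ such that $Y=\sup_{x\ge0}(\mathsf e[0,x]-K_0x)$ satisfies $\mathbb E_Ne^{c_0Y}\le C$ for all $N$.*

*Proof.* Let $T$ be the largest integer $j\ge0$ with $\mathsf e[0,j]\ge K_0j$. Since $Y\le K_0(T+1)$, it suffices to show that $\mathbb P_N(T=j)\le e^{-j}$ for large $j$. The constants $C$ below do not depend on $K_0\ge1$.

Suppose $T=j$ and $x_N\ge2j$. Then $\mathsf e[0,2j]\le2K_0j$, so there is a first $8K_0$-regular point $\xi\in[j,2j)$. It is determined by the particles before it. Fix these particles, and let $n$ be their number.

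By (4.1), $M=M(\xi)$ satisfies $|M_\lambda|\le8K_0\min(\lambda^{-1},2j)$. For $j\ge1/\lambda_0$, it follows that
$$\int\tilde\lambda e^{-\tilde\lambda t/2}|M_\lambda|\,d\nu\le CK_0(\lambda_0^{-1}+t)^{a-1}(1+t/j)^{-1}.$$
Given a small $\eta>0$, choose $\lambda_0=\lambda_0(K_0,\eta)$ so that $\delta(t)=\eta(1+t)^{-\gamma}(1+t/j)^{-1}$ controls $M$.

Write the remaining particles as $\xi+X(t_i)$, and let $\tilde{\mathsf e}$ be the measure of the reference configuration $(t_i)$. On $\{T=j\}$, (3.5) gives
$$\tilde{\mathsf e}[0,t]\le t+K_0(2j+2t+1)+C_0\eta\,\tilde{\mathsf e}[0,t]+C_0\lambda_0^{-4}.$$
So $\tilde{\mathsf e}[0,t]\le8K_0(t+j)$ for small $\eta$ and large $j$. By (3.5) again, $|U_M|\le C\eta K_0j$ for large $j$. Fix $\eta$ so that this is at most $\beta K_0j/2$.

The integral over the remaining particles, restricted to $\{T=j\}$, is then at most $e^{\beta K_0j/2}Z_{N-n}\le e^{\beta K_0j/2}C^nZ_N$. Also $H(\xi)\ge K_0j-j-n$. If instead $x_N<2j$, the same bounds hold with $\xi=x_N$ and $n=N$. Hence
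$$\mathbb P_N(T=j)\le\sum_n\frac{(2j)^n}{n!}\,C^ne^{\beta(j+n)-\beta K_0j/2},$$
which is at most $e^{-j}$ if $K_0$ is large. ∎

For nonincreasing $\delta\ge0$, the definition of $Y$ gives
$$\int_{[0,\ell]}\delta\,d\mathsf e\le K_0\int_0^\ell\delta+\delta(0)Y.\tag{4.2}$$

**Lemma 7.** *There is $\varepsilon_0>0$ with the following property. Let $1\le r\le t$ and $\varepsilon\le\varepsilon_0$. Let $\phi$ be Lipschitz on $[0,\infty)$ and supported in $[0,t]$, with $|\phi|\le\varepsilon$ and $|\phi'|\le\varepsilon/r$. Then*
$$\mathbb E_Ne^{\int\phi\Psi}\le C\exp\big(C\varepsilon^2t+C\varepsilon r^{a-1}t\big).$$

*Proof.* Let $\chi$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Write $\phi=\phi_1+\phi_2+\phi_3$, where
$$\phi_1(x)=\phi(x)-\phi(0)\chi(x/r),\qquad\phi_2(x)=\phi(0)(\chi(x/r)-\chi(x)),\qquad\phi_3=\phi(0)\chi .$$
By Hölder's inequality it suffices to treat each $3\phi_i$. Proposition 6 handles $\phi_3$, since $|\int\phi_3\Psi|\lesssim\varepsilon\,\mathsf e[0,1]$.

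For $i=1,2$, put $w_i=\frac3{2\beta}I\phi_i$ and $X=(\mathrm{id}+w_i)^{-1}$. Completing the square and substituting $x_j=X(t_j)$ gives
$$\mathbb E_Ne^{3\int\phi_i\Psi}\le e^{C\varepsilon^2t}\,\mathbb E_N\Big[e^{-\beta\int_0^{t_N}((\Psi^X)^2X'-\Psi^2)}\prod_jX'(t_j)\Big].$$

We now bound the derivatives of $w_i$. Since $\phi_1(0)=0$, the derivative $w_1'$ is a multiple of $I\phi_1'$. Integrating by parts where $x-y>r$ gives $|w_1'|\lesssim\varepsilon r^{a-1}$. For $x\ge3t/2$ and $j=1,2$, we have $|w_1^{(j)}(x)|\lesssim\varepsilon tx^{a-1-j}$.

For $w_2$, split the integral smoothly near $y=x/2$. Differentiate the kernel in the left part and $\phi_2$ in the right part. This gives $|w_2^{(j)}(x)|\lesssim\varepsilon(1+x)^{a-j}(1+x/r)^{-1}$ for $j=1,2$.

So (3.3) holds with the following $t$-profile and $1$-profile, respectively:
$$\delta_1(x)=C\varepsilon r^{a-1}(1+x/t)^{-1-\gamma},\qquad\delta_2(x)=C\varepsilon(1+x)^{a-1}(1+x/r)^{-a-\gamma}.$$
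Both satisfy $\delta_i(0)\lesssim\varepsilon$ and $\int\delta_i\lesssim\varepsilon r^{a-1}t$. The last expectation is at most $\mathbb E_Ne^{C\int\delta_i\,d\mathsf e}$. Conclude by (4.2) and Proposition 6. ∎

Let $L$ be a large power of $2$, and define the continuous function
$$g(x)=L^{-\alpha}|M_{1/L}(x)|+\int_{1/L}^1\lambda^{\alpha-1}|M_\lambda(x)|\,d\lambda .$$
From now on, $\ell$ is the first point $\ge L$ that is $K$-regular for $\mathsf e+g\,dx$, with $K$ as in the next proposition. It is determined by the particles before it.

**Proposition 8.** *There is $K$, independent of $L$, such that for every $A$, all $L\ge L(A)$ and all $N$,*
$$\mathbb E_N\exp\Big(A\,\frac{\ell\wedge x_N}L+\frac{c_0Y}2\Big)\le C_A .$$

*Proof.* Let $t\ge2L$, and let $r\in[1,L]$ be a power of $2$. The function $\Delta_r=M_{1/r}-M_{2/r}$ is the convolution of $\Psi$ with the Lipschitz kernel $(e^{-x/r}-e^{-2x/r})1_{x>0}$.

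The quantity $r^{-1}\int_0^t|\Delta_r|$ is the average over $u\in[0,r)$ of $\sum_{j\ge0:\,u+jr\le t}|\Delta_r(u+jr)|$. This sum is a maximum over at most $2^{t/r+1}$ choices of signs. Each signed sum equals $\int\phi\Psi$ for some $\phi$ supported in $[0,t]$ with $|\phi|\lesssim1$ and $|\phi'|\lesssim1/r$.

Take $\varepsilon=cr^{\alpha'-1}$ with $c$ small. Since $\alpha'>\frac12>a$, Jensen's inequality and Lemma 7 give
$$\mathbb E_N\exp\Big(\frac\varepsilon r\int_0^t|\Delta_r|\Big)\le\exp(Cr^{2\alpha'-2}t).$$
So $\int_0^t|\Delta_r|\le Cr^{\alpha'}t$, except with probability $\exp(-r^{2\alpha'-2}t)$. These bounds for all $r$, and the bound $\mathsf e[0,t]\le Ct$, hold simultaneously except with probability $C\exp(-cL^{2\alpha'-2}t)$.

On that event $\int_0^t|M_1|\le\mathsf e[0,t]$, and telescoping gives $\int_0^t|M_\lambda|\lesssim\lambda^{-\alpha'}t$ for dyadic $\lambda\in[1/L,1]$. The identity
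$$M_\lambda(x)=M_\mu(x)+(\mu-\lambda)\int_0^xe^{-\lambda(x-y)}M_\mu(y)\,dy\tag{4.3}$$
extends this to all $\lambda\in[1/L,1]$. As $\alpha>\alpha'$, we obtain $\mathsf e[0,t]+\int_0^tg\le C_*t$ with $C_*$ independent of $L$.

With $K=8C_*$, there is then a regular point in $[t/2,t]$. Hence
$$\mathbb P_N(\ell\wedge x_N>t)\le C\exp(-cL^{2\alpha'-1}\,t/L).$$
Since $2\alpha'>1$, Cauchy–Schwarz and Proposition 6 finish the proof. ∎

## 5. Excursions

An *excursion* is a finite configuration $\omega=(t_1,\dots,t_n)$ with $t_n<\ell(\omega)<\infty$. Let $\mathcal E$ be the set of excursions, with Lebesgue measure $d\omega$ in each dimension $n$. We write $H(\omega)$ and $M(\omega)$ for the values at $\ell$, and $Y(\omega)$ for the supremum defining $Y$, restricted to $x\le\ell$.

By (4.1), $|n-\ell|=|I\Psi(\ell)|\lesssim\ell^a$. For large $L$ we thus have
$$\ell/2\le n\le2\ell,\qquad H(\omega)\le K\ell,\qquad|M_\lambda(\omega)|\le K/\lambda,\qquad g(\ell)\le K .$$
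Applying (4.3) with $\mu=1/L$ gives
$$|M_\lambda(\omega)|\le2KL^\alpha\quad(\lambda\ge1/L),\qquad|M_\lambda(\omega)|\le2KL^{\alpha-1}\min(\ell,\lambda^{-1})\quad(\lambda\le1/L).\tag{5.1}$$
Put $\bar M_\lambda(\omega)=M_\lambda(\omega)1_{\lambda\ge1/L}$. The bounds on $g(\ell)$ and $\lambda|M_\lambda|$ imply
$$\int(\lambda\wedge1)^{-\gamma}|\bar M_\lambda|\,d\nu\lesssim1.\tag{5.2}$$
We also allow the symbol $\omega=\varnothing$, with $\bar M(\varnothing)=0$.

### Power series in the older memory

From now on, $\mathcal W$ is the algebra of finite complex measures on the set of finite multisets $\pi$ of positive numbers. The product is convolution under union, and the norm is total variation. Let $m_\lambda$ be the unit mass at $\{\lambda\}$. Then $F\in\mathcal W$ is the absolutely convergent power series
$$F=\int\prod_{\lambda\in\pi}m_\lambda\,F(d\pi).$$
Families of elements of $\mathcal W$ are always measurable kernels, integrated set by set. We write $\Lambda(\pi)=\sum_{\lambda\in\pi}\lambda$. Bounded functions of $\Lambda$ act on $\mathcal W$ by multiplication of measures.

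If $\|m'_\lambda\|\le1$ for all $\lambda$, the substitution $F\mapsto F(m')$ is an algebra homomorphism of norm one. This includes evaluation at a Borel function with values in $[-1,1]$. Substitutions commute with the constructions of Proposition 5.

Set $\rho=L^{-a-\gamma}$. We represent the memory after an excursion $\omega$ as
$$M_\lambda=\bar M_\lambda(\omega)+\rho\,m_\lambda/\lambda .\tag{5.3}$$
Both $M$ and the enlarged function $M^\sharp_\lambda=\bar M_\lambda+L^{-a}m_\lambda/\lambda$ are controlled by
$$\delta(t)=C_1\lambda_0^{1-\gamma}(1+t)^{-\gamma}(1+\lambda_0t)^{-1}+C_1L^{-a}(1+t)^{a-1},\tag{5.4}$$
with $C_1$ independent of $\lambda_0$ and $L$. For the first term, use (5.2) and
$$\tilde\lambda e^{-\tilde\lambda t/2}\lesssim(\lambda\wedge1)^{-\gamma}\lambda_0(1+\lambda_0t)^{-1-\gamma}.$$
The second term is a direct integration.

Fix $\lambda_0$ so small that, for all large $L$, we have $\delta(0)\le\eta_0$ and $(1+2\beta_0)C_0\delta(0)\le c_0/20$. Note that $\|\delta\|_2\lesssim1$ and $\int_0^t\delta\lesssim1+(t/L)^a$.

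By (3.5) and (4.2), any function $M$ controlled by $\delta$ satisfies, on any reference configuration,
$$(1+\beta)\big(\|H_M(t)-H(t)\|+\|\mathcal J_M(t)\|\big)\le C_2(1+t/L)+c_0Y/20,\tag{5.5}$$
where $C_2\ge1$. For an excursion and $t=\ell$, we may use $Y(\omega)$ here, and we call the right side $W(\omega)$.

Now let the next reference excursion be $\omega'$, of length $\ell$, and let $X$ be the map attached to (5.3). Formula (2.3) at $\xi=X(\ell)$ becomes
$$M'_\lambda=e^{-\lambda X(\ell)}M_\lambda+\int_0^\ell e^{-\lambda(X(\ell)-X(t))}\Psi^M(t)X'(t)\,dt .\tag{5.6}$$
Define $m'_\lambda\in\mathcal W$ by $M'_\lambda=\bar M_\lambda(\omega')+\rho m'_\lambda/\lambda$.

**Lemma 9.** *With $\theta=CL^{-\gamma}$,*
$$\|m'_\lambda-e^{-\lambda\ell}m_\lambda\|\le\theta\,(1-e^{-\lambda\ell}).$$
*In particular $\|m'_\lambda\|\le1$ for large $L$.*

*Proof.* The average of $\delta$ over any interval $[t,\ell]$ is at most $\|\delta\|_2\ell^{-1/2}$. Hence
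$$\|e^{-\lambda(X(\ell)-X(t))}-e^{-\lambda(\ell-t)}\|\lesssim L^{-1/2}\lambda(\ell-t)e^{-\lambda(\ell-t)/2}.$$
Let $\Delta=\|\Psi^MX'-\Psi\|$. By (3.2), (3.4) and $H(\omega')\le K\ell$,
$$\int_0^\ell\Delta\lesssim\ell^{1/2},\qquad\Delta\lesssim\ell^{-1/2}(1+|\Psi|)\quad\text{on }[\ell/2,\ell].$$
So $\ell$ is $CL^{-1/2}$-regular for $\Delta\,dt$. By (4.1), the integral in (5.6) differs from $M_\lambda(\omega')$ by at most $CL^{-1/2}\min(\ell,\lambda^{-1})$.

By (5.1), both $M_\lambda(\omega')-\bar M_\lambda(\omega')$ and $e^{-\lambda X(\ell)}\bar M_\lambda(\omega)$ have norm $\lesssim L^{\alpha-1}\min(\ell,\lambda^{-1})$. Since $\alpha>\frac12$, we conclude that
$$\|m'_\lambda-e^{-\lambda\ell}m_\lambda\|\lesssim(L^{-1/2}+L^{\alpha-1}/\rho)\min(1,\lambda\ell).$$
Finally, $L^{\alpha-1}/\rho=L^{-\gamma}$. ∎

### The chain without older memory

In this subsection $\beta=\beta_0$ and $p_0=p^*(\beta_0)$. Put $Q(d\omega)=e^{-\beta_0H(\omega)-p_0n(\omega)}d\omega$.

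**Lemma 10.** *For every $A$ and all $L\ge L(A)$, we have $Q(e^{10W+A\ell/L})\le C_A$. Also $Q(\mathcal E)\ge1/C$ for large $L$.*

*Proof.* By (5.1), $M(\omega)$ is controlled by (5.4) with the second term multiplied by $(1+t/\ell)^{-a-\gamma}$. This profile has integral $\lesssim\ell/L$. Hence (3.6), (4.2), Proposition 6 and Jensen's inequality give
$$|\log(Z_j(M(\omega))/Z_j)|\lesssim\ell/L\qquad\text{for all }j.$$
By the Markov property, the law of the first excursion under $\mathbb P_N$, on $\{n<N\}$, is therefore
$$e^{O(\ell/L)}\,\frac{Z_{N-n}\,e^{p_0n}}{Z_N}\,Q(d\omega).$$

The sequence $Z_Ne^{-(p_0+1/L)N}$ tends to zero, so it has infinitely many record minima. At these $N$, the fraction is at least $e^{-n/L}$ for every $n$. Proposition 8 and monotone convergence give the upper bound.

The sequence $Z_Ne^{-(p_0-1/L)N}$ is unbounded, so it has infinitely many record maxima. At these $N$, the fraction is at most $e^{n/L}$. Since $N\le K_0x_N+Y$, Proposition 8 shows that $\mathbb P_N(\ell\le CL<x_N)\ge\frac12$ for large $N$. This gives the lower bound. ∎

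Consider the kernels
$$T_u(\omega,d\omega')=\exp\big(U_{\bar M(\omega)}(\omega')-u\,n(\omega')/L\big)\,Q(d\omega'),\qquad|U_{\bar M(\omega)}(\omega')|\le W(\omega').$$
For bounded $u$ and large $L$, they are strictly positive Hilbert–Schmidt kernels on $L^2(Q)$. By Jentzsch's theorem, the spectral radius is a simple eigenvalue with a positive eigenfunction. It is continuous in $u$.

At $u=0$ the spectral radius lies between $Q(e^{-W})$ and $Q(e^W)$, hence in $[1/C,C]$ by Lemma 10. Since $n/L\ge\frac12$, there are $u$ with $|u|\le C$ and $h>0$ such that $T_uh=h$ and $Q(h)=1$. This equation defines $h$ on all of $\mathcal E\cup\{\varnothing\}$.

Cauchy–Schwarz gives $\sup h\lesssim\|h\|_2\le(\sup h)^{1/2}$, and also $1\le h(\omega)\,Q(he^{W+|u|n/L})$. So $1/C\le h\le C$. The Markov kernel $\Pi(\omega,d\omega')=T_u(\omega,d\omega')h(\omega')/h(\omega)$ therefore satisfies
$$e^{-W-C\ell/L}\,Q\le\Pi(\omega,\cdot)\le e^{W+C\ell/L}\,Q.\tag{5.7}$$
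In particular it satisfies Doeblin's condition uniformly in $L$.

For a function $E(\omega,\omega')$, write $\Pi[E](\omega)=\int E(\omega,\omega')\Pi(\omega,d\omega')$. In such expressions $\ell,n,W$ refer to $\omega'$. Lemma 10 gives
$$\Pi[e^{9W+A\ell/L}]\le C_A\qquad(L\ge L(A)).\tag{5.8}$$

## 6. Analytic normalization

Let $\mathfrak B$ be the Banach algebra of bounded kernels $G:\mathcal E\cup\{\varnothing\}\to\mathcal W$, with the supremum norm. Define
$$[G]=\sup_{\omega,\omega'}\|G(\omega)-G(\omega')\|+\sup_\omega\|(1\wedge L\Lambda)G(\omega)\|.$$
This seminorm vanishes exactly on scalars. Let $\mathfrak G$ be the completion of $\mathfrak B/\mathbb C$ for it. Put
$$\nabla G=G(\omega')(m')-G(\omega),\qquad\nabla_0G=e^{-\Lambda\ell}G(\omega')-G(\omega),\qquad\Pi_0G=G+\Pi[\nabla_0G].$$
We claim that
$$\|\nabla_0G\|\le\frac\ell L[G],\qquad\|\nabla G-\nabla_0G\|\le\theta\,\frac\ell L[G].\tag{6.1}$$
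The first bound follows from $1-e^{-\Lambda\ell}\le(\ell/L)(1\wedge L\Lambda)$. For the second, Lemma 9 and convexity in $\theta\in[0,1]$ give, for each multiset $\pi$,
$$\Big\|\prod_{\lambda\in\pi}m'_\lambda-e^{-\Lambda\ell}\prod_{\lambda\in\pi}m_\lambda\Big\|\le\prod_{\lambda\in\pi}\big(e^{-\lambda\ell}+\theta(1-e^{-\lambda\ell})\big)-e^{-\Lambda\ell}\le\theta(1-e^{-\Lambda\ell}).$$
By (6.1), $\nabla$ and $\nabla_0$ extend to $\mathfrak G$.

The operator $\Pi_0$ has no spectral gap. The following estimate replaces one.

**Lemma 11.** *For $F\in\mathfrak B$, we have $\|\Pi_0F\|\le\|F\|$ and $\sum_{j\ge0}[\Pi_0^jF]\le C_3\|F\|$. The sequence $\Pi_0^jF$ converges in $\mathfrak B$ to a scalar $\langle F\rangle_0$.*

*Proof.* The first bound is clear. By (5.7), all the measures $|\Pi_0F(\omega)|$ are dominated by a single measure $\mathsf m$ of mass $\lesssim\|F\|$. Since $\ell\ge L$, it follows that $|\Pi_0^{j+1}F(\omega)|\le e^{-jL\Lambda}\mathsf m$.

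Let $o_j$ and $s_j$ be the two terms of $[\Pi_0^jF]$. Summing the geometric series gives $\sum s_j\lesssim\|F\|$. Doeblin's condition gives $o_{j+1}\le(1-c)o_j+Cs_j$, so $\sum o_j\lesssim\|F\|$.

The part of $\Pi_0^jF$ on nonempty multisets tends to zero by dominated convergence. The constant term evolves by $\Pi$ and converges by Doeblin's condition. ∎

For complex $z$ with $|z-\beta_0|<L^{-2}$, and $M$ as in (5.3), define
$$V_z(\omega,\omega')=(-zH_M+\mathcal J_M)(\omega')-(-\beta_0H_{\bar M}+\mathcal J_{\bar M})(\omega').$$
The substitution $m\mapsto L^{-\gamma}m$ turns $H_{M^\sharp}$ into $H_M$, and the constant term of both is $H_{\bar M}$. The same holds for $\mathcal J$. Thus (5.5), applied to $M^\sharp$, gives
$$\|V_z\|\le L^{-\gamma}W+L^{-2}(K\ell+W)\lesssim L^{-\gamma}W.\tag{6.2}$$

**Proposition 12.** *For large $L$, there are holomorphic functions $G(z)\in\mathfrak G$ and $q(z)\in\mathbb C$ on $|z-\beta_0|<L^{-2}$, real for real $z$, such that*
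$$\Xi=V_z-q\,n/L+\nabla G\qquad\text{satisfies}\qquad\Pi[e^\Xi]=1,\quad\|\Xi\|\lesssim L^{-\gamma}W .$$

*Proof.* For $F\in\mathfrak B$, consider the linear equation $q\Pi[n/L]-\Pi[\nabla_0G]=F$. By Lemma 11, it has the solution
$$q=\frac{\langle F\rangle_0}{\langle\Pi[n/L]\rangle_0},\qquad G=\sum_{j\ge0}\Pi_0^j\big(F-q\Pi[n/L]\big),$$
with $[G]+|q|\lesssim\|F\|$. The denominator is at least $\frac12$.

The equation $\Pi[e^\Xi]=1$ is this linear equation with
$$F=\Pi\big[V_z+(\nabla-\nabla_0)G+(e^\Xi-1-\Xi)\big].$$
At $(G,q)=0$, this $F$ has norm $O(L^{-\gamma})$. On a ball $[G]+|q|\le CL^{-\gamma}$, it is holomorphic in $(z,G,q)$ and has Lipschitz constant $O(L^{-\gamma})$ in $(G,q)$, by (5.8), (6.1) and (6.2).

For a suitable $C$ and large $L$, the contraction principle applies on this ball. The iterates starting from $0$ are holomorphic in $z$, real for real $z$, and uniformly convergent. ∎

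Define $\mathcal PF=\Pi[e^\Xi F(\omega')(m')]=F+\Pi[e^\Xi\nabla F]$. This operator on $\mathfrak B$ is holomorphic in $z$. For large $L$,
$$\|(\mathcal P-\Pi_0)F\|\le CL^{-\gamma}[F]\le\frac{[F]}{4C_3}.\tag{6.3}$$

**Lemma 13.** *Suppose $F_{j+1}=\Pi_0F_j+E_j$ in $\mathfrak B$, where $\|E_j\|\le[F_j]/(2C_3)+\eta_j\|F_j\|$ and $\sum\eta_j<\infty$. Then $F_j$ converges to a scalar, and*
$$\sup_j\|F_j\|+\sum_j[F_j]\lesssim e^{2\sum\eta_j}\|F_0\|.$$

*Proof.* Put $u_j=\|F_0\|+\sum_{i<j}\|E_i\|$. Duhamel's formula and Lemma 11 give $\|F_j\|\le u_j$ and $\sum_{i\le j}[F_i]\le C_3u_j$. Hence
$$u_{j+1}\le\|F_0\|+\tfrac12u_{j+1}+\sum_{i\le j}\eta_iu_i .$$
Gronwall's lemma bounds $u_j$. Then $F_j\to\langle F_0\rangle_0+\sum\langle E_i\rangle_0$. ∎

In particular $\mathcal P^jF$ converges to a scalar $\langle F\rangle$. By Vitali's theorem, $\langle F\rangle$ is holomorphic in $z$ whenever $F$ is. Moreover,
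$$\sum_j[\mathcal P^jF]\lesssim\|F\|,\qquad\sup_j[\mathcal P^jF]\lesssim[F].\tag{6.4}$$
For the second bound, telescoping and Lemma 11 give $[F]\le C_3\|(1-\Pi_0)F\|$. With (6.1) and (6.3), this shows that $[F]$ and $\|(1-\mathcal P)F\|$ are comparable. Now use that $\mathcal P^j$ is uniformly bounded and commutes with $1-\mathcal P$.

## 7. Proof of Theorem 1, parts 1 and 2

Fix a large $L$ and a real $\beta$ with $|\beta-\beta_0|<L^{-2}$. In this section constants may depend on $L$, except where stated. Define the holomorphic function
$$\tilde p(z)=p_0+(u+q(z))/L .$$

### The normalized chain

A *state* is a pair $\sigma=(\omega,m)$, where $m$ is a Borel function with values in $[-1,1]$. We evaluate all power series at $m$. From $\sigma$, choose $\omega'$ with the probability law $e^\Xi\Pi(\omega,d\omega')$ and move to $(\omega',m')$. This defines a Markov chain $(\sigma_j)$ with transition operator $\mathcal P$, law $\mathbf P$ and filtration $(\mathcal F_j)$.

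The step from $\sigma_j$ lays down *piece* $j$. Starting from the cut $\xi_j$, it places $n_j$ particles at $\xi_j+X(t_i)$ and sets $\xi_{j+1}=\xi_j+X(\ell)$. By (5.8), $n_j$ has a conditional exponential moment that is bounded uniformly in $\sigma_j$.

Unless stated otherwise, $\sigma_0=(\varnothing,0)$ and $\xi_0=0$. The memory (5.3) of $\sigma_j$ is then $M(\xi_j)$.

One step has density
$$\frac{h(\omega')}{h(\omega)}\exp\big(-\beta H_M+\mathcal J_M-\tilde p(\beta)n+\nabla G\big)$$
with respect to $d\omega'$, and $e^{\mathcal J_M}$ is the Jacobian to the actual positions.

Along any sequence of pieces with $n$ particles in total, $\sum\nabla G=o(n)$ uniformly. Indeed, for $G'\in\mathfrak B$ the sum $\sum\nabla G'$ telescopes, and $|\sum\nabla(G-G')|\lesssim n[G-G']$ by (6.1). Hence the first $J$ pieces have Lebesgue density
$$\exp\big(-\beta H(\xi_J)-\tilde p(\beta)n+o(n)\big),\tag{7.1}$$
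where $n$ is their total particle number.

### Averages along the chain

For a bounded function $\psi$ of $d$ gaps, let $S_j(\psi)$ be the sum of $\psi(y_{i+1},\dots,y_{i+d})$ over the particles $x_i$ of piece $j$. It depends on pieces $j,\dots,j+d$.

Take $\psi=\exp(\mathrm i\sum k_ry_r)$. Then $\mathbf E[S_j(\psi)\mid\mathcal F_j]=F_\psi(\sigma_j)$ for some $F_\psi\in\mathfrak B$ that is holomorphic in $z$. To see this, fix the next $d+1$ excursions. By successive substitution, all gaps and weights are elements of $\mathcal W$. In each piece $\|X(t)-t\|\lesssim(\ell/L)^a$, so
$$\|S_j(\psi)\|\le n_j\exp\Big(C_\psi\sum(\ell/L)^a\Big),$$
where the sum is over these pieces. Since $a<1$, this is integrable against the weights by (5.8).

Put $\bar n=\langle F_1\rangle$, which is at least $L/2$ for real $z$. Then
$$\bar\psi:=\frac{\langle F_\psi\rangle}{\bar n}=\lim_{j\to\infty}\frac{\mathbf ES_j(\psi)}{\mathbf En_j}\tag{7.2}$$
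is real analytic in $\beta$.

For $\varepsilon>0$, let $\mathcal B_n(\varepsilon)$ be the event that the average of $\psi$ over the first $n$ particles differs from $\bar\psi$ by more than $\varepsilon$. We claim that, uniformly in the initial state,
$$\mathbf P(\mathcal B_n(\varepsilon))\le C_\varepsilon e^{-c_\varepsilon n}.\tag{7.3}$$
Choose $l$ so that $\|\mathcal P^lF_\psi-\langle F_\psi\rangle\|$ is small. In each residue class of $j$ modulo $l+d+1$, the variables $S_j-\mathbf E[S_j\mid\mathcal F_{j-l}]$ are martingale differences with bounded conditional exponential moments. Chernoff's bound gives exponential concentration of $J^{-1}\sum_{j<J}S_j(\psi)$ at $\langle F_\psi\rangle$. Applying this to $\psi$ and to $1$, with $J=\lfloor n/\bar n\rfloor$, proves (7.3).

### Upper bounds on the half-line

Almost every configuration in $\Omega_N$ decomposes uniquely into pieces and a nonempty remainder. To find the decomposition, apply $X^{-1}$, cut at $\ell$, update the state, and repeat. The remainder has $r\ge1$ particles, and its reference configuration satisfies $\ell>t_r$.

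By (3.6), the total weight of such remainders is $Z_r\mathbb E_r[e^{U_M};\ell>t_r]$. Since $r\le K_0t_r+Y$, the bound (5.5) and Proposition 8 show that this is at most $CZ_re^{-r/L}$. With (7.1), we obtain
$$Z_N\le e^{o(N)}\sum_{r=1}^Ne^{\tilde p(\beta)(N-r)}Z_re^{-r/L}.\tag{7.4}$$
Thus $p^*\le\max(\tilde p,\,p^*-1/L)$, and so $p^*\le\tilde p$.

Conversely, adding one particle with $t_1\le1$ after a cut has weight at least $c>0$. Summing (7.1) over $J$ then shows that $\sum_NZ_Ne^{-(\tilde p-\varepsilon)N}=\infty$ for every $\varepsilon>0$. Hence $p^*(\beta)=\tilde p(\beta)$. Since $\beta_0$ was arbitrary, $p^*$ is real analytic on $(0,\infty)$.

Now restrict the decomposition to $\mathcal B_N(\varepsilon)$. The terms of (7.4) with $r\ge\varepsilon N/8$ are exponentially smaller than $e^{p^*N}$. In the other terms, the first $N-r$ particles lie in $\mathcal B_{N-r}(\varepsilon/2)$. So (7.3) gives, for large $N$,
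$$\int_{\mathcal B_N(\varepsilon)}e^{-\beta H(x_N)}dx\le e^{(p^*-c_\varepsilon)N}.\tag{7.5}$$

### Passing to the two models

Let $f$ be supported in $[0,S]$. For $x>0$,
$$|Df(S+x)|\le\|f\|_\infty\big(x^{-a}-(S+x)^{-a}\big).$$
Therefore, with a constant depending only on $a$,
$$0\le\|Df\|_2^2-\int_0^S(Df)^2\le C\|f\|_\infty^2S^{1-2a}.\tag{7.6}$$
For $S=N$, the same quantity bounds the difference between $\|Df\|_2^2$ and the energy $H^{\rm per}$ of the periodic extension of $f$. Indeed, both differ by at most that amount from the integral (2.1) restricted to $[0,N]^2$.

*Upper bounds.* In the interval model, $H^{\rm int}\ge H(x_N)$. In the periodic model, (1.1) gives $\|f\|_\infty\le\log^2N$ with probability tending to one, and on this event $H^{\rm per}\ge H(x_{N-1})-o(N)$. Hence both partition functions are at most $e^{p^*N+o(N)}$.

*Lower bounds.* Take $\beta=\beta_0$. With probability tending to one, the first $N$ pieces of the chain all have $\ell\le N^{a/2}$. On this event, stop at the first cut $\xi$ preceded by $n\ge N-2\sqrt N$ particles. Then $\sqrt N\le N-n\le2\sqrt N$.

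By Lemma 9 and induction, $|m_\lambda|\le1-e^{-2\lambda N}$ at every cut up to $\xi$. Thus (2.2) and (5.2) give
$$\sup_{[0,\xi]}|f|\le C\rho N^a+o(N^a),$$
with $C$ independent of $L$.

Divide $(\xi,N)$ into $N-n$ equal cells, which have length $1+o(1)$. Put one particle anywhere in each cell; in the periodic model, put the last one at $N$. These choices have volume $e^{o(N)}$.

On $(\xi,N)$, the function $f$ is the sum of an affine function bounded by $CN^a$ and a bounded function with bounded variation on each cell. By (2.1),
$$\|D(f1_{(\xi,N)})\|_2^2\lesssim N^{2a}N^{(1-2a)/2}+\sqrt N=o(N).$$
Also $H(\xi)\lesssim N$ by (3.5). Applying (7.6) and its periodic version, we see that both $H^{\rm int}$ and $H^{\rm per}$ are at most $H(\xi)+C\rho^2N+o(N)$, again with $C$ independent of $L$.

The decomposition into pieces is unique, so (7.1) gives
$$\liminf_{N\to\infty}N^{-1}\log Z_N^{\rm int/per}\ge p^*(\beta_0)-C\rho^2 .$$
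Letting $L\to\infty$ sends $\rho$ to $0$. Since $\beta_0$ was arbitrary, part 1 follows with $p=p^*$.

*The bulk limit.* Divide (7.5) by the partition functions and use the energy comparisons from the upper bounds. In both models, the average of each $\psi=\exp(\mathrm i\sum k_ry_r)$ converges in probability to $\bar\psi$. The empirical gap distributions are tight, because the mean gap is at most $1$. They therefore converge to the marginals of a stationary law $\mu_\beta$ with $\mu_\beta(\psi)=\bar\psi$, which is analytic in $\beta$.

By linearity, (7.2) computes $\mu_\beta$ on all trigonometric polynomials of the gaps. Apply it to
$$\chi_n=\Big|\frac1n\sum_{i<n}\psi(y_{i+1},\dots,y_{i+d})-\bar\psi\Big|^2 .$$
Moving the start of this window within piece $j$ changes $\chi_n$ by $O(n_j/n)$. So (7.3), started from $\sigma_j$, gives $\sup_j\mathbf ES_j(\chi_n)\to0$. Thus $\mu_\beta(\chi_n)\to0$. The functions $\psi$ and their shifts span a dense subspace of $L^2(\mu_\beta)$, so $\mu_\beta$ is ergodic. This proves part 2. ∎

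## 8. Bragg peaks

Fix $k\in2\pi\mathbb Z$, and take $L$ large depending on $k$. Let $w_j=f(\xi_j)$. Since $\xi_j+w_j$ is an integer,
$$\mathcal T_j:=\sum_{x\in\text{piece }j}e^{\mathrm ikx}=e^{-\mathrm ikw_j}\sum_ie^{\mathrm ikX(t_i)}.$$
By (2.2), $w_j=\int M_\lambda(\xi_j)\,d\nu$. This function of the state is not in $\mathfrak B$, but its martingale increments are square summable, as we now show.

### The phase

Insert (5.3) and write $\int M_\lambda\,d\nu=\sum_{r\ge0}w^{(r)}$. Here $w^{(0)}$ is the part with $L\lambda\ge1$, and for $r\ge1$, $w^{(r)}$ is the part with $2^{-r}\le L\lambda<2^{1-r}$. Then
$$\|w^{(r)}\|\lesssim2^{ra},\qquad[w^{(r)}]\lesssim2^{r(a-1)}.$$
Put $\varepsilon_l=\sum_r[\mathcal P^lw^{(r)}]$. By (6.4) and Minkowski's inequality,
$$\Big(\sum_l\varepsilon_l^2\Big)^{1/2}\lesssim\sum_r2^{r(a-1/2)}<\infty,\tag{8.1}$$
uniformly in $z$ and $L$. Define
$$d_l=\sum_r\Big(\nabla\mathcal P^lw^{(r)}-\Pi[e^\Xi\nabla\mathcal P^lw^{(r)}]\Big).$$
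Then $\|d_l\|\lesssim\varepsilon_l\,\ell/L$ and $\Pi[e^\Xi d_l]=0$. For real $z=\beta$, the value of $d_l$ on the step from $\sigma_{j-l-1}$ to $\sigma_{j-l}$ is
$$\mathbf E[w_j\mid\mathcal F_{j-l}]-\mathbf E[w_j\mid\mathcal F_{j-l-1}].$$

### The amplitude

Define elements of $\mathfrak B$, holomorphic in $z$, by
$$F_0=\Pi\Big[e^\Xi\sum_ie^{\mathrm ikX(t_i)}\Big],\qquad F_{l+1}=\Pi\big[e^{\Xi-\mathrm ikd_l}F_l(\omega')(m')\big].$$
The integrals converge by (5.8), with $A$ a constant multiple of $1+|k|$. Since $\Pi[e^\Xi d_l]=0$,
$$F_{l+1}-\mathcal PF_l=\Pi\big[e^\Xi(e^{-\mathrm ikd_l}-1)\nabla F_l\big]+F_l\,\Pi\big[e^\Xi(e^{-\mathrm ikd_l}-1+\mathrm ikd_l)\big].$$
The norm of the right side is at most
$$C_k\big(\varepsilon_l[F_l]+\varepsilon_l^2\|F_l\|\big)\le\frac{[F_l]}{4C_3}+C_k'\varepsilon_l^2\|F_l\|.$$
By (6.3), (8.1) and Lemma 13, the $F_l$ are bounded uniformly in $z$ and converge to a scalar $\mathfrak a_k(z)$. This limit is holomorphic by Vitali's theorem.

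### Identification

Let $z=\beta$ be real, and put $\mathcal Y_j=e^{\mathrm ik\mathbf Ew_j}\mathcal T_j$. Induction on $l\le j$ gives
$$\mathbf E[\mathcal Y_j\mid\mathcal F_{j-l}]=\exp\big(-\mathrm ik(\mathbf E[w_j\mid\mathcal F_{j-l}]-\mathbf Ew_j)\big)\,F_l(\sigma_{j-l}).$$
The variance of $\mathbf E[w_j\mid\mathcal F_{j-l}]$ is $\lesssim\sum_{l'\ge l}\varepsilon_{l'}^2$. So the left side tends to $\mathfrak a_k$ in $L^2$ as $l\to\infty$, uniformly in $j\ge l$.

The variables $\mathcal Y_j$ are $\mathcal F_{j+1}$-measurable and bounded in $L^2$. Expanding the square therefore shows that
$$\frac1J\sum_{j=i}^{i+J-1}\mathcal Y_j\longrightarrow\mathfrak a_k\quad\text{in }L^2\text{ as }J\to\infty,\text{ uniformly in }i.$$
Moreover $|\mathbf Ew_{j+1}-\mathbf Ew_j|\lesssim\varepsilon_j\to0$. Hence $|J^{-1}\sum_{j=i}^{i+J-1}\mathcal T_j|\to|\mathfrak a_k|$ in $L^2$, when first $i\to\infty$ and then $J\to\infty$. These $J$ pieces contain $J(\bar n+o(1))$ particles, in probability.

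Let $\psi_n=|n^{-1}\sum_{j=1}^ne^{\mathrm ikx_j}|^2$, a trigonometric polynomial of the gaps, and take $J=\lfloor n/\bar n\rfloor$. The values of $\psi_n$ on the windows starting in piece $i$ differ from one another by $O(n_i/n)$. They therefore all tend in probability to $|\mathfrak a_k|^2/\bar n^2$, when first $i\to\infty$ and then $n\to\infty$. Since $\psi_n\le1$ and the $n_i$ are bounded in $L^2$, formula (7.2) yields
$$B_k(\beta)=\lim_{n\to\infty}\mu_\beta(\psi_n)=\frac{\mathfrak a_k(\beta)\,\mathfrak a_{-k}(\beta)}{\bar n(\beta)^2}.$$
So $B_k$ is real analytic near $\beta_0$, and hence on $(0,\infty)$.

Finally, (1.1), part 2 and Fatou's lemma give
$$\mu_\beta\big((x_j-j)^2\big)\le C_s/\beta\qquad\text{for all }j.\tag{8.2}$$
By stationarity and $\cos t\ge1-t^2/2$, it follows that $B_k(\beta)\ge1-C_sk^2/(2\beta)$. The analytic function $B_k$ is thus positive for all large $\beta$, so its zeros are bounded and isolated. This proves part 3. ∎

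### Proof of Corollary 2

The sequence $\mu_\beta(e^{\mathrm ikx_j})$ is positive definite. Its Cesàro limit and $B_k$ both equal the atom at $0$ of its spectral measure. By (8.2), the number of $j\ge1$ with $x_j\le R$ differs from $R$ by $O(1)$ in $L^1$. This gives the formula for $\mathfrak g$. A pair correlation tending to a constant would force $B_{2\pi}(\beta)=0$, which happens only on a discrete set.

By (8.2), the partial sums of $y_j-1$ are bounded in $L^2$. This sequence is therefore a coboundary: $y_j-1=u_j-u_{j-1}$, where $(u_j)$ is a stationary square-integrable function of the gaps. The point process $\{j+u_j\}_{j\in\mathbb Z}$ is $\mathbb Z$-invariant and has gap law $\mu_\beta$.

Its periodic intensity measure has Fourier coefficients $\mu_\beta(e^{\mathrm iku_0})$, $k\in2\pi\mathbb Z$. By ergodicity, their squared moduli are $B_k(\beta)$. The density is therefore nonconstant whenever $B_{2\pi}(\beta)>0$. ∎
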